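# Projective toroidal compactifications of period images

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every period map, after Stein factorization, has a toroidal completion by nilpotent orbits whose target is a projective variety. An ample class is given by a multiple of the Griffiths bundle minus a boundary divisor. This proves a conjecture of Deng and Tsimerman. We also obtain projective toroidal completions for admissible variations of mixed Hodge structure with neat monodromy.

## 1. Introduction

Griffiths asked for good completions of arbitrary period maps. The toroidal form of this problem is the subject of Kato–Usui [KU] and Kato–Nakayama–Usui [KNU3, KNU4], who add nilpotent orbits to $\Gamma\backslash D$ as boundary points. The best previous results are as follows.

- Locally symmetric varieties have projective toroidal compactifications (Tai, in [AMRT, Ch. IV]). So do mixed Shimura varieties [P].
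- Open period images are quasi-projective, in the pure and mixed cases (Bakker–Brunebarbe–Tsimerman [BBT]). Pure period images have projective Baily–Borel compactifications (Bakker–Filipazzi–Mauri–Tsimerman [BFMT]). These forget the extension data of the limit mixed Hodge structures.
- Over a surface, Deng–Robles [DR] constructed a toroidal completion as an algebraic space. They asked whether it is the Proj of a bundle $m\Lambda-\sum a_iZ_i$. Special cases are treated under Torelli hypotheses in [GGR], and for one-dimensional period images in [MZ].
- In every dimension, Deng–Tsimerman [DT] constructed a toroidal completion as an algebraic space. They conjectured that it can always be chosen projective [DT, §2.2].

### Statement

Let $\hat S$ be a smooth connected projective variety and $S$ the complement of a simple normal crossing divisor. Let $S$ carry a polarized integral variation of Hodge structure with unipotent local monodromy. Write $(H,Q)$ for its fibre, $\mathfrak g$ for the Lie algebra of $\operatorname{Aut}(H,Q)$, $\Gamma$ for the monodromy group, and $\Lambda=\bigotimes_p\det F^p$ for the canonically extended Griffiths bundle. For a cone $\sigma$, write $\langle\sigma\rangle$ for its span and $\sigma^\circ$ for its relative interior.

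Each connected stratum $I$ of $\hat S$ has a cone $\sigma_I$ generated by the local monodromy logarithms. It is embedded in $\mathfrak g_{\mathbb R}$ up to $\Gamma$. If $I$ lies in the closure of $J$, there is an inclusion $\sigma_J\subset\sigma_I$.

Following [DT], a **monodromy complex** $\Sigma$ is a family of finite rational subdivisions of the $\sigma_I$ into sharp cones, such that these inclusions carry cones onto cones.

A **model** for $\Sigma$ is a morphism $\bar S\to\hat S$ from a smooth connected projective variety with two properties:

- the preimage of the boundary is a simple normal crossing divisor $\bigcup Z_i$;
- at each $p\in\bar S$, the monodromy logarithms $N_i$ of the components through $p$ lie in a single cone of $\Sigma$.

Toroidal resolution gives models that are isomorphisms over $S$. Let $\rho_p$ be the smallest such cone and $F_p$ a limit Hodge filtration at $p$. The extended period map is the map of sets
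$$\Phi_\Sigma(p)=\big(\rho_p,\ \exp(\langle\rho_p\rangle_{\mathbb C})F_p\big)\bmod\Gamma .$$

**Theorem A.** *Every monodromy complex has a refinement $\Sigma$ carrying a function $\psi$ that is rational linear on each cone, compatible with the inclusions, positive away from $0$, and has the following property. For every model $\bar S$ for $\Sigma$ and all large $m$, the $\mathbb Q$-line bundle*
$$m\Lambda-\sum_i\psi(N_i)Z_i$$
*is semiample. It defines a morphism $f:\bar S\to Y$ onto a normal projective variety, whose fibres are exactly the connected components of the fibres of $\Phi_\Sigma$.*

The space $Y$ is the completion of Deng–Tsimerman, so this proves their conjecture. It also gives the Proj description sought by Deng–Robles, in every dimension, for the Stein factorization and a suitable $\Sigma$. As in the classical case, $Y$ is a blow-up of the Baily–Borel model $B=\operatorname{Proj}\bigoplus_kH^0(\bar S,k\Lambda)$ along an ideal supported at infinity.

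The definitions above make sense in the mixed case.

**Theorem B.** *Let $S$ carry an admissible graded-polarized integral variation of mixed Hodge structure with neat monodromy. There are a monodromy complex $\Sigma$, a model $\bar S\supset S$, and a morphism with connected fibres from $\bar S$ onto a normal projective variety that contracts a curve if and only if $\Phi_\Sigma$ is constant on it.*

We do not construct a weak fan in the sense of [KNU3], and none is needed.

### Method

Tai's proof uses a concave piecewise linear function on a convex cone containing all the monodromy cones at a cusp. In general there is no such convex cone. We work instead on the abstract complex $X$ obtained by gluing the monodromy cones.

- In §3, Hodge norms give concave functions on parts of $X$.
- In §4, we patch these across different weight filtrations. The patching is governed by the ratios of the coordinates, as in the space of ratios of [KNU4, §4].
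- In §5, we approximate the result by a piecewise linear function while keeping its slopes positive.
- In §6, we prove ampleness. This step builds on the analysis of extension data by Green–Griffiths–Robles [GGR].
- In §7, we reduce the mixed case to the pure one.

## 2. Preliminaries

### 2.1 Results used

A *Hodge cone* is a rational polyhedral cone $\tau\subset\mathfrak g_{\mathbb R}$ such that $(\tau,F)$ generates a nilpotent orbit for some $F$. Monodromy weight filtrations are centred at $0$. We use the following standard facts [S, CK, CKS].

**(H1)** All $N\in\tau^\circ$ have the same weight filtration $W(\tau)$. Up to shift, $(W(\tau),F)$ is a mixed Hodge structure polarized by each such $N$: we have $i^{p-q}Q(u,N^k\bar u)>0$ for nonzero primitive $u\in\operatorname{gr}_k$ of type $(p,q)$. Conversely, these conditions and transversality imply that $(\tau,F)$ generates a nilpotent orbit. Elements of $\langle\tau\rangle$ are morphisms of type $(-1,-1)$, so $\langle\tau\rangle$ embeds in $\operatorname{gr}_{-2}\mathfrak g$. One may replace $F$ by an $\mathbb R$-split filtration with the same graded pieces.

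**(H2)** For a face $\rho$ of $\tau$, each $\operatorname{gr}^{W(\rho)}_aH$ is a nilpotent orbit for $\tau$, polarized by means of $Q$ and any fixed $N\in\rho^\circ$. Its weight filtration is induced by $W(\tau)$, shifted by $a$.

**(H3)** For a nilpotent orbit $(N_1,\dots,N_r;F)$, the filtrations $W(N_1+\dots+N_k)$ have commuting gradings $\eta_k$, with $\operatorname{tr}(\eta_k\eta_l)=\operatorname{tr}(\eta_k^2)$ for $k\le l$. A common eigenvector with eigenvalues $l_k$, in any tensor construction, has squared Hodge norm $\asymp\prod y_k^{\,l_k-l_{k-1}}$ at $\exp(i\sum y_kN_k)F$. Here $l_0=0$ and $y_1\ge\dots\ge y_r\gg0$.

We also use two recent theorems.

**(R1)** [DR, §2] Let $\rho,\sigma$ be Hodge cones. The $\gamma\in\Gamma$ such that $\gamma\rho^\circ$ meets $\sigma^\circ$, and such that $\gamma\rho$ and $\sigma$ generate nilpotent orbits with a common $F$, lie in finitely many double cosets of the integral centralizers of $\sigma$ and $\rho$.

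**(R2)** [BFMT, Cor. 1.3] The bundle $\Lambda$ is semiample.

### 2.2 Monodromy complexes

The existence of monodromy complexes, and of $Y$ as a complex space, is due to [DT]. We include proofs because §7 needs a variant.

**Lemma 2.1.** *For Hodge cones $\rho,\sigma$, only finitely many linear maps $\langle\rho\rangle\to\langle\sigma\rangle$ are induced by elements $\gamma\in\Gamma$ with $\gamma\rho^\circ\cap\sigma^\circ\neq\emptyset$.*

*Proof.* Let $(\sigma,F)$ generate a nilpotent orbit. Then $F$ is transversal for $\gamma\rho$, and the weight filtration on $\gamma\rho^\circ$ is constantly $W(\sigma)$. The Hodge–Riemann forms are positive at one point of $\gamma\rho^\circ$ and never degenerate on it. By (H1), $(\gamma\rho,F)$ generates a nilpotent orbit. Now apply (R1). ∎

**Lemma 2.2.** *Monodromy complexes exist.*

*Proof.* Let $\mathcal P$ be the set of partial linear maps of $\bigsqcup\sigma_I$ obtained by composing the inclusions and their partial inverses. We first show that $\mathcal P$ is finite.

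Start from a composite with domain $\rho$, and continue composing without lowering the dimension of the domain. By Lemma 2.1, applied to the faces of the $\sigma_I$, only finitely many linear maps on $\langle\rho\rangle$ occur. The domains are intersections of $\rho$ with preimages of the $\sigma_I$ under these maps, so they too are finite in number. Each composite has finitely many one-step continuations. Induction on $\dim\rho$ proves finiteness.

Now define $\mathcal P$-stable closed polyhedral sets $X_k$ of dimension at most $k$, descending from $\bigsqcup\sigma_I$. Subdivide $X_k$ rationally so that its intersections with the following are subcomplexes: the domains of maps in $\mathcal P$, the faces of the $\sigma_I$, and the faces of cones constructed at earlier stages. Let $X_{k-1}$ be the $\mathcal P$-saturation of the $(k-1)$-skeleton.

The component of $X_k\setminus X_{k-1}$ containing $x$ is the intersection, over all $g\in\mathcal P$ defined at $x$, of the preimages of the open $k$-cells containing $g(x)$. So it is a relatively open rational cone, and $\mathcal P$ maps components onto components.

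We obtain a $\mathcal P$-stable partition into open cones, each of whose faces is a union of parts. Take its barycentric subdivision, using as barycentre the sum of the primitive generators in $\mathfrak g\cap\operatorname{End}H_{\mathbb Z}$. ∎

### 2.3 The analytic completion

**Lemma 2.3.** *Let $\bar S$ be a model for $\Sigma$ whose monodromy lies in a neat subgroup $\Gamma'\subset\Gamma$ of finite index. The fibres of $\Phi_\Sigma$ are closed analytic sets. Their connected components are the fibres of a morphism $f:\bar S\to Y$ onto a normal compact complex space. The bundle $\Lambda$ descends to $Y$. So does a multiple of $\sum\psi(N_i)Z_i$, for any compatible $\psi$ that is rational linear on each cone.*

*Proof.* Put $\Gamma_\rho=\Gamma'\cap\exp\langle\rho\rangle$, and let $D_\rho$ be the set of nilpotent orbits of faces of $\rho$. By [KU, Theorems A and B], $\Gamma_\rho\backslash D_\rho$ is a Hausdorff log manifold. In particular, it locally maps injectively to an analytic space. Near each $p$, the map $\Phi_\Sigma$ is induced by a log morphism $\varphi_p:U_p\to\Gamma_{\rho_p}\backslash D_{\rho_p}$.

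After shrinking $U_p$, its image is covered by a compact subset of the space $D^\sharp_{\rho_p}$ of nilpotent $i$-orbits. The $i$-orbits contained in a single nilpotent orbit $(\rho,\Omega)$ are covered, modulo $\Gamma_\rho$, by a compact subset of $D^\sharp_\rho$.

The map $D^\sharp_{\rho,[:]}\to D^\sharp_\rho$ is proper and surjective, and $D^\sharp_{\rho,[:]}\to D_{\mathrm{SL}(2)}$ is continuous and equivariant [KNU4, 4.4.3, 4.5.2]. The group $\Gamma$ acts properly on $D_{\mathrm{SL}(2)}$ (see [KNU4, §6.1]). So only finitely many $\gamma$ move the second compact set to meet the first. Hence a fibre of $\Phi_\Sigma$ meets $U_p$ in finitely many fibres of $\varphi_p$. It is therefore closed analytic, and its components do not change if we work modulo $\Gamma'$.

Let $C$ be a component, with value $(\rho,\Omega)$. The stabilizer of $(\rho,\Omega)$ in $\Gamma'$ is $\Gamma_\rho$ [KU, Prop. 7.4.3]. So the germs $\varphi_p$ glue along $C$ to a morphism $\varphi:U\to\Gamma_\rho\backslash D_\rho$.

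Shrinking $U$, we may view $\varphi$ as a holomorphic map to an analytic space with compact fibre $C$. It is then proper on arbitrarily small neighbourhoods of $C$. The components of its fibres are compact and open in fibres of $\Phi_\Sigma$, so they are components of the latter. Hence the local Stein factorizations glue to $f$, and $Y$ is Hausdorff.

Near $C$, the bundle $\Lambda$ is pulled back by $\varphi$. A multiple of $\psi|_\rho$ is integral on $\log\Gamma_\rho$, so it lifts to a local section of the groupified log structure at $(\rho,\Omega)$. This section pulls back to an equation for the corresponding multiple of $\sum\psi(N_i)Z_i$. Both bundles are thus trivial near $C$, and they descend. ∎

## 3. Concave functions from Hodge norms

Fix a monodromy complex and glue its cones along the inclusions. After two barycentric subdivisions the result is a simplicial complex. Embed it in $\mathbb R^n$ as a union $X$ of coordinate cones, with one coordinate $y_v$ for each ray. We call these cones *cells*. Each is realized as a Hodge cone, uniquely up to $\Gamma$.

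Define the **depth** of a cell by
$$d(\tau)=\sum_k k^2\dim\operatorname{gr}_k^{W(\tau)}H .$$
By (H2), if $\tau\subset\kappa$ then $d(\tau)\le d(\kappa)$, with equality exactly when $W(\tau)=W(\kappa)$. In that case we call $\kappa$ a **level coface** of $\tau$. We allow $\kappa=\tau$.

For $\tau\ne0$, let $\mathfrak z=\bigoplus\mathfrak z_k$ be the centralizer of $\tau$ in $\operatorname{gr}^{W(\tau)}\mathfrak g_{\mathbb R}$. Let $\mathcal L_\tau$ be the space of linear forms on $\mathfrak z_{-2}$ that are invariant under all graded isometries of $\operatorname{gr}^{W(\tau)}H_{\mathbb R}$ commuting with $\tau$.

Every level coface embeds in $\mathfrak z_{-2}$. So each $\ell\in\mathcal L_\tau$ defines a linear function on every level coface. By invariance, this function does not depend on the realization.

For any $F$ generating a nilpotent orbit with $\tau$, the form $\ell$ is invariant under the Hodge circle, and $\mathfrak z_{-1}$ is a Hodge structure of weight $-1$. Call $\ell$ **positive** if
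$$b_\ell(a,a')=-\ell([a,a'])$$
polarizes $\mathfrak z_{-1}$ for every such $F$. Call it **semipositive** if the corresponding Hermitian forms are positive semidefinite. Let $\mathcal K_\tau$ be the convex cone of positive forms.

**Proposition 3.1.** *Let $\rho\subset\rho'$ be cells with $e=d(\rho')-d(\rho)>0$. On the union of the $\tau^\circ$ with $\tau\supset\rho'$ there is a continuous positive function $\phi=\phi_{\rho,\rho'}$, homogeneous of degree one. On each $\tau$ it depends only on $W(\rho)$ and $W(\rho')$, and it has the following properties.*

*(a) It is smooth and concave on $\tau^\circ$. For $z\in\tau^\circ$ there is a semipositive $\ell_z\in\mathcal L_\tau$ with $\ell_z(z)=\phi(z)$ and $\ell_z\ge\phi$ on the interior of every level coface of $\tau$.*

*(b) If $\rho=0$ and $d(\rho')=d(\tau)$, then the $\ell_z$ are positive, their restrictions span $\langle\tau\rangle^*$, and $\phi$ is strictly concave on $\tau^\circ$ in nonradial directions.*

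*(c) Let $N_1,\dots,N_r$ generate the rays of $\tau$, and let $d_k$ be the depth of the face spanned by the first $k$ of them. If $\rho$ and $\rho'$ are spanned by the first $a$ and the first $b$, then*
$$\phi\Big(\sum y_kN_k\Big)^e\asymp\prod_{a<k\le b}y_k^{\,d_k-d_{k-1}}\qquad(y_1\ge\dots\ge y_r>0).$$

*Proof.* **Definition.** Put $H'=\operatorname{gr}^{W(\rho)}H$, and let $W'$ be the weight filtration of $\rho'$ on $H'$. With $j$ running over the indices for which $0\ne W'_j\ne H'$, let
$$\omega\in\bigotimes_j\det W'_j\ \subset\ \bigotimes_j\textstyle\bigwedge^{\dim W'_j}H'$$
be an integral generator. By (H2), the space on the right is a sum of polarized nilpotent orbits for $\tau$. The vector $\omega$ spans a mixed Hodge substructure and is killed by $\tau$.

Use the notation of (c), and let $\eta_k$ be the gradings of $H'$ from (H3). They vanish for $k\le a$. For $k\ge a$, summing traces over the $W'_j$ gives
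$$\eta_k\omega=-\operatorname{tr}(\eta_k\eta_b)\,\omega=-(d_{\min(k,b)}-d_a)\,\omega. \tag{1}$$
In particular, $\omega$ has weight exactly $-e$ for $\tau$.

Let $E$ be the associated graded, for the weight filtration of $\tau$, of the pure summand containing $\omega$. For $z\in\tau^\circ$, let $u\in E_e$ be the solution of $z^eu=\omega$. It is real, primitive and of type $(p,p)$. Put
$$q(z)=Q(u,\omega)=Q(u,z^eu)>0 .$$

The form $Q(\,\cdot\,,\omega)$ is a constant multiple of the projection $\omega^\vee$ to $\bigotimes_j\det(H'/W'_{-j-1})$, trivialized by an integral generator. Define
$$\phi(z)=|\omega^\vee(u)|^{-1/e}.$$
This involves only the lattice, the two filtrations and $z$, so it is well defined on $X$. On $\tau^\circ$ it is a constant multiple of $q^{-1/e}$.

**Concavity.** Let $v\in\langle\tau\rangle$. Since $z^evu=v\omega=0$, the Lefschetz decomposition of $vu$ is $p_0+zp_1$, with $p_0\in E_{e-2}$ and $p_1\in E_e$ primitive real Hodge classes. Put $B_t(x,x')=Q(x,(z+tv)^ex')$ on $E_e$. Differentiating $(z+tv)^eu_t=\omega$ at $t=0$ gives
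$$u'=-e\,p_1,\qquad q'=-B'(u,u)=-e\,Q(u,vz^{e-1}u),$$
$$q''=-B''(u,u)+2B(u',u')=e(e-1)\,Q(p_0,z^{e-2}p_0)+e(e+1)\,Q(p_1,z^ep_1).$$
Thus $q''\ge0$, with equality only if $vu=0$. So $\phi$ has convex superlevel sets. Being positive and homogeneous of degree one, it is concave.

**Slopes.** Elements of $\mathfrak z$ commute with $\tau$, so they preserve both filtrations and act on $E$ by $Q$-skew operators. Those of negative degree kill $\omega$. Put
$$\ell_z(v)=\frac{\phi(z)}{q(z)}\,Q(u,vz^{e-1}u)\qquad(v\in\mathfrak z_{-2}).$$
This form lies in $\mathcal L_\tau$. On each level coface, $\phi$ is given by the same formula as on $\tau$, and $\ell_z$ is its differential at $z$. Concavity gives $\ell_z\ge\phi$ there.

For $x,x'\in\mathfrak z_{-1}$ the vectors $xu,x'u\in E_{e-1}$ are primitive, and
$$b_{\ell_z}(x,x')=\frac{2\phi(z)}{q(z)}\,Q(xu,z^{e-1}x'u).$$
So $\ell_z$ is semipositive. This proves (a).

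In case (b), write $G=\operatorname{gr}^{W(\tau)}H$. Then $u$ spans the line $\bigotimes_j\det G_{\ge -j}$. An operator killing $u$ preserves every $G_{\ge-j}$, so it is zero if it has negative degree. Hence $x\mapsto xu$ is injective on $\mathfrak z_{-1}$, and $q''>0$ for all $v\neq0$. This gives positivity and strict concavity. It also shows that no $v\ne0$ is killed by all the $\ell_z$.

**Size and continuity.** Take $F$ to be $\mathbb R$-split for $\tau$. Then $\|\omega\|^2_{\exp(iz)F}=c_e\,q(z)$, where $c_e>0$ depends only on $e$. So (c) follows from (1), (H3) and homogeneity.

Let $z'$ lie in the interior of a face $\tau'\supset\rho'$ of $\tau$, and let $z\in\tau^\circ$. Then
$$c_e\,q(z'+z/s)=s^e\,\|\omega\|^2_{\exp(isz')\exp(iz)F}.$$
By the one-variable $\mathrm{SL}_2$-orbit theorem for $(z',\exp(iz)F)$, the right side tends to $c_e\,q(z')$ as $s\to\infty$, where $q(z')$ is computed on $\tau'$. Finally, a nonnegative concave function on $\tau^\circ$ extends continuously to the polyhedron $\tau$ [R, Thm. 10.3]. The limit just computed shows that this extension agrees with $\phi$ on $\tau'^\circ$. ∎

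**Corollary 3.2.** *The cone $\mathcal K_\tau$ is open in $\mathcal L_\tau$, and $\mathcal L_\tau\to\langle\tau\rangle^*$ is surjective.*

*Proof.* For a fixed $F$, the forms positive for $F$ make up a connected component of the open set where $b_\ell$ is nondegenerate. By (b), this component is the same for all $F$. Surjectivity is part of (b). ∎

## 4. A global concave function

For a cell $\tau$, possibly zero, put
$$T_\tau=\bigcup_{\kappa\supset\tau}(\kappa+\langle\tau\rangle)\subset\mathbb R^n .$$
Thus $T_0=X$. We call $\kappa+\langle\tau\rangle$ the *cone of $\kappa$*. Each $z\in T_\tau$ lies in $\kappa^\circ+\langle\tau\rangle$ for a unique $\kappa=\kappa(z)\supset\tau$.

A **support** of a function $g$ at $z$ is a form $\ell\in\mathcal K_{\kappa(z)}$ such that $\ell(z)=g(z)$, and $\ell\ge g$ near $z$ on the cones of all level cofaces of $\kappa(z)$. If $g$ is concave on these cones, the inequality holds throughout them.

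We say that $g$ is **good** at $z$ if every supergradient at $z$ of its restriction to the cone of $\kappa(z)$ is the restriction of a support.

Let $A\subset\langle\tau\rangle$ be a rational subspace. Let $P$ be the compact space $((T_\tau/A)\setminus0)/\mathbb R_{>0}$. An **$A$-barrier** is a continuous, positively homogeneous function $g:T_\tau\to\mathbb R$ such that:

- $g(z+a)=g(z)+g(a)$ for $a\in A$;
- $g$ is good at every point outside $A$;
- $g(z+z')>g(z)+g(z')$ whenever $z,z'\notin A$ lie in one cone and have different images in $P$.

Convex combinations of $A$-barriers are $A$-barriers.

**Proposition 4.1.** *There is a $0$-barrier $\Psi$ on $X$ that is positive away from $0$.*

The functions $\phi_{0,\tau}$ have the required strictness, but they tend to $0$ at faces of smaller depth. We patch them with the other $\phi_{\rho,\rho'}$, by a construction modelled on Harder–Narasimhan filtrations.

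*Proof.* **Step 1: scales.** Let $\bar d$ be the largest depth, and write $d(z)=d(\kappa(z))$. For $l\ge1$ put
$$t_l(z)=\max_{d(\rho)\ge l}\ \min_{v\in\rho}y_v ,$$
with $t_l=0$ for $l>\bar d$. These functions are continuous. In the notation of Proposition 3.1(c), $t_l=y_k$ for $d_{k-1}<l\le d_k$, and $t_l=0$ for $l>d(z)$.

Call $l$ a *gap* of $z$ if $l=0$ or $t_l>t_{l+1}$. For a gap $l>0$, choose $s\in(t_{l+1},t_l)$ different from all coordinates of $z$. The rays with $y_v>s$ span a face $\rho_l$ of depth $l$. This face is the same for all points near $z$, and its weight filtration does not depend on $s$. Put $\rho_0=0$. For gaps $i<j$, the function $\phi_{ij}=\phi_{\rho_i,\rho_j}$ is then defined and continuous near $z$.

Fix a large integer $K$ and put $\theta_l=K^lt_l$. For an interval of integers $I=(i,j]$, let $\mu(I)$ be the geometric mean of the $\theta_l$ with $l\in I$. When $i$ and $j$ are gaps, put $\phi_I=K^{(i+j+1)/2}\phi_{ij}$. By Proposition 3.1(c), there is $c_0\ge1$, independent of $K$ and $z$, with
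$$c_0^{-1}\mu(I)\le\phi_I\le c_0\,\mu(I).$$

**Step 2: a minimum over partitions.** Fix $c_1>2\bar d c_0^2$. Then fix $c_2$ so large that $\delta=2^{\bar d+1}/c_2$ satisfies $2\bar d\,c_1^{\bar d}c_0^2\,\delta^{1/\bar d}<1$. Take $K>c_2$.

A partition $\pi$ of $(0,d(z)]$ into intervals is *allowed* at $z$ if:

1. $\mu(I')\le2\mu(I)$ for each $I\in\pi$ and each initial segment $I'$ of $I$;
2. $\theta_{l+1}\le c_2\theta_l$ at each interior cut $l$.

Since $K>c_2$, every cut of an allowed partition is a gap. Define
$$u_\pi=\sum_{I\in\pi}c_1^{|I|}\phi_I,\qquad \Psi_K(z)=\min_{\pi\text{ allowed at }z}u_\pi(z).$$

Every interval $J$ has a *canonical partition*: cut at the corners of the concave envelope of the partial sums of $\log\theta_l$. Its pieces satisfy $\mu(I')\le\mu(I)$, and $\theta_{l+1}\le\theta_l$ at its cuts. The mean of each piece is at most the largest mean of an initial segment of $J$. In particular, allowed partitions exist.

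**Step 3: a minimizing partition satisfies 1 and 2 strictly.** Suppose equality holds in 1 for $I$. The canonical partition of $I$ then has pieces shorter than $I$, with means at most $2\mu(I)$. Their total cost is at most
$$2\bar d\,c_1^{|I|-1}c_0\,\mu(I)<c_1^{|I|}c_0^{-1}\mu(I).$$
Substituting them for $I$ gives a cheaper allowed partition, a contradiction.

Suppose equality holds in 2 at the cut $l$ between consecutive intervals $I$ and $J$. Condition 1 gives $\theta_{l+1}\le2\mu(J)$ and $\mu(I)\le2^{\bar d}\theta_l$. So $\mu(I)\le\delta\mu(J)$. Every initial segment of $I\cup J$ therefore has mean at most $2\delta^{1/\bar d}\mu(J)$. The canonical partition of $I\cup J$ costs at most
$$2\bar d\,c_1^{\bar d}c_0\,\delta^{1/\bar d}\mu(J)<c_0^{-1}\mu(J).$$
This again contradicts minimality.

**Step 4: local form of $\Psi_K$.** Let $z\ne0$, put $d=d(z)$, and let $z'$ be close to $z$. The $\theta_l(z')$ with $l>d$ are small. By condition 1, a partition allowed at $z'$ has an interval ending at $d$. Its restriction to $(0,d]$ is allowed at $z$, because the conditions are closed.

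Conversely, by Step 3, a minimizer at $z$ followed by the canonical partition of $(d,d(z')]$ is allowed at $z'$. Hence
$$\Psi_K(z')=\min_{\pi\text{ minimizing at }z}u_\pi(z')+O(t_{d+1}(z')).$$
So $\Psi_K$ is continuous, and it extends continuously by $\Psi_K(0)=0$. On the level cofaces of $\kappa(z)$ the error term vanishes. There $\Psi_K$ is locally a finite minimum of positive combinations of the functions of Proposition 3.1. In particular, it is concave on each cell.

**Step 5: strictness.** Put $\Psi=\sum_{K>c_2}\varepsilon_K\Psi_K$, with $\varepsilon_K>0$ small enough for uniform convergence on compact sets.

Fix $z\neq 0$, and work near $z$ on the level cofaces of $\kappa(z)$. For all large $K$, condition 2 forbids every interior cut. Then $\Psi_K$ is a positive multiple of $\phi_{0,\kappa(z)}$. So locally $\Psi$ is a positive multiple of $\phi_{0,\kappa(z)}$ plus finitely many of the minima from Step 4.

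Proposition 3.1(b) gives strict concavity in nonradial directions. Each supergradient at $z$ is a sum of convex combinations of differentials of the active terms. It therefore extends to a positive form plus semipositive forms $\ell_z$, and this sum is a support. ∎

## 5. Piecewise linear approximation

Call a piecewise linear function $u$ **ample** at $z$ if it has a support $\ell$ at $z$ whose contact set $\{\ell=u\}$, in the cones of the level cofaces, coincides near $z$ with a linear subspace of $\langle\kappa(z)\rangle$.

A finite minimum of functions ample at $z$ is ample at $z$. To see this, average the supports of the functions that attain the minimum at $z$. The new contact set is the intersection of the old ones with the locus where those supports agree.

**Proposition 5.1.** *Let $g_0,g_1$ be $A$-barriers on $T_\tau$ that agree with one rational linear form on $A$ and satisfy $g_0<g_1$ off $A$. Then there is a homogeneous rational piecewise linear $\psi$ with $g_0\le\psi\le g_1$ that is ample at every point outside $A$ and satisfies $\psi(z+a)=\psi(z)+\psi(a)$ for $a\in A$.*

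*Proof.* We use descending induction on $\dim A$, for all $\tau$ at once. If $T_\tau=A$ there is nothing to prove. Put $g_s=(1-s)g_0+sg_1$ and $h=g_{1/2}$. We construct local solutions and then patch them by taking a minimum, as in Richberg's regularization.

**Step 1: choices near a point.** Fix $x_0\in T_\tau\setminus A$ and put $\kappa=\kappa(x_0)$. The set
$$O=\{z\in T_\tau:\kappa(z)\supset\kappa\}$$
is open in both $T_\tau$ and $T_\kappa$. Each of its points has the same cell in both.

Choose a compact neighbourhood $U$ of $[x_0]$ in $P$, contained in the image of $O\setminus A$. Choose a linear complement $A^c$ of $A+\mathbb Rx_0$ in $\mathbb R^n$. Let $\mathsf S$ be the unit sphere of $T_\kappa\cap A^c$, and choose $R$ with $\mathsf S+Rx_0\subset O$.

By strict superadditivity, the following hold for $(x,s,c)=(x_0,\tfrac12,h(x_0))$:

- (i) $g_s(z+x)-c>h(z)$ for $z$ in a fixed compact set of representatives of $\partial U$;
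- (ii) $g_s(v+(R+1)x)-c>g_s(v+Rx)$ for $v\in\mathsf S$;
- (iii) $g_s(-x)+c<0$, if $\kappa=\tau$.

By compactness they hold for all nearby $(x,s,c)$ with $x\in\langle\kappa\rangle$.

Choose $s_1<s_2<\frac12$ close to $\frac12$. Let $\ell_0$ be a support of $g_{s_2}$ at $x_0$. It agrees with $g_{s_2}$ on $A$. By strict superadditivity, $\ell_0>g_{s_2}$ off $A+\mathbb R_{\ge0}x_0$ on the cones of the level cofaces of $\kappa$.

By Corollary 3.2, there is $\ell_1\in\mathcal L_\kappa$ vanishing on $A$ with $\ell_1(x_0)=1$. For small $\epsilon>0$, the form $\ell=\ell_0+\epsilon\ell_1$ satisfies
$$\ell\in\mathcal K_\kappa,\qquad \ell(x_0)<h(x_0),\qquad \ell>g_{s_2}\text{ off }A\text{ on these cones}. \tag{2}$$
Choose a rational $x\in\langle\kappa\rangle$ close to $x_0$, and adjust $\epsilon$ so that $c=\ell(x)$ is rational. Then (i)–(iii) hold for $s=s_1,s_2$, and $g_{s_1}(x)<g_{s_2}(x)<c$.

**Step 2: barriers for a larger subspace.** Put $A'=A+\mathbb Rx$. For $j=1,2$ and $z\in T_\kappa$, define
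$$\hat g_j(z)=\max\{g_{s_j}(z+rx)-rc\ :\ r\in\mathbb R,\ z+rx\in T_\tau\}.$$
By (iii) and $g_{s_j}(x)<c$, this is the rational linear form $a+rx\mapsto h(a)+rc$ on $A'$. It is homogeneous, and additive under translation by $A'$.

Any $z\notin A'$ equals some $v+Rx$ with $v\in\mathsf S$, up to scaling and translation by $A'$. For such $z$, the function of $r$ is concave and tends to $-\infty$ as $r\to+\infty$, uniformly in $v$. By (ii), its maximum is attained at some $r>0$. So $\hat g_j$ is continuous, and for $z\notin A'$ the maximizing point $z^*=z+rx$ lies in $O\setminus A$.

Evaluating at maximizing points shows that $\hat g_j$ inherits strict superadditivity, and that $\hat g_1<\hat g_2$ off $A'$.

We check that $\hat g_j$ is good at $z\notin A'$. A supergradient $\lambda$ of $\hat g_j$ at $z$ satisfies $\lambda(x)=c$ and is also a supergradient at $z^*$. We have $g_{s_j}\le\hat g_j$, with equality at $z^*$. So $\lambda$ is a supergradient of $g_{s_j}$ at $z^*$, and it extends to a support $\ell'$ of $g_{s_j}$. From $\ell'\ge g_{s_j}$ and $\ell'(x)=c$ we get $\ell'\ge\hat g_j$.

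Thus $\hat g_1$ and $\hat g_2$ are $A'$-barriers on $T_\kappa$.

**Step 3: the local solution.** By induction there is a rational piecewise linear $u$ with $\hat g_1\le u\le\hat g_2$, ample outside $A'$. By (2), $\ell>\hat g_2$ off $A'$ on the cones of the level cofaces of $\kappa$, and $\ell=u$ on $A'$. So $u$ is ample along $A'$ as well. Moreover:

- $u\ge g_0$ on $O$;
- $u>h$ over $\partial U$, by (i);
- $u(x_0)\le\ell(x_0)<h(x_0)$.

**Step 4: patching.** Choose finitely many pairs $(U_\alpha,u_\alpha)$ such that the sets $\{u_\alpha<h\}\cap\operatorname{int}U_\alpha$ cover $P$. Put
$$\psi(z)=\min\{u_\alpha(z):[z]\in U_\alpha\}$$
off $A$, and $\psi=h$ on $A$. Then $g_0\le\psi\le h$.

Near a point of $\partial U_\alpha$, the function $u_\alpha$ does not attain the minimum. So off $A$, the function $\psi$ is locally a finite minimum of ample rational piecewise linear functions. By compactness of $P$, it has finitely many linear pieces. ∎

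Apply Proposition 5.1 on $X$ with $A=0$, $g_0=\Psi$ and $g_1=2\Psi$. The resulting $\psi$ is positive away from $0$. It has a local support at every nonzero point, so it is concave on each cell.

Let $\Sigma$ be the subdivision of the cells into the domains of linearity of $\psi$ and their faces. It is a monodromy complex refining the given one. Ampleness at an interior point of a cone of $\Sigma$ says:

**(P)** *Let $0\ne\rho\in\Sigma$ with $\rho^\circ\subset\tau^\circ$. There is $\ell\in\mathcal K_\tau$ such that $\ell=\psi$ on $\rho$, and $\ell>\psi$ on $\rho'\setminus\rho$ for every $\rho'\in\Sigma$ that has $\rho$ as a face and has the same weight filtration.*

## 6. Proof of Theorem A

Let $\bar S$ be a model for $\Sigma$, and put $Z_\psi=\sum\psi(N_i)Z_i$.

Some model with monodromy in a neat subgroup of finite index maps onto $\bar S$. Semiampleness descends along surjective morphisms of normal projective varieties, and $\Phi_\Sigma$ is compatible with pullback. So we may assume the hypothesis of Lemma 2.3.

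By that lemma and (R2), we have morphisms
$$\bar S\xrightarrow{\,f\,}Y\xrightarrow{\,\pi\,}B,$$
with $Y$ Moishezon and $B$ projective, and $Z_\psi$ descends to $Y$ as a $\mathbb Q$-line bundle. We must show that $-Z_\psi$ is $\pi$-ample.

The next lemma is a form of the discreteness of higher extension data [GGR, BBT].

**Lemma 6.1.** *Let $\mathfrak n$ be a real nilpotent Lie algebra with a mixed Hodge structure of weights $\le-3$. Consider a holomorphic map from the universal cover of a compact curve to $\exp\mathfrak n_{\mathbb C}/\exp F^0\mathfrak n$. Suppose it has monodromy in $\exp\mathfrak n$ and logarithmic derivative in $F^{-1}/F^0$. Then it is constant.*

*Proof.* Suppose it is constant modulo $W_{-k}$, as it is for $k=3$. The real group acts freely on each such quotient, so the monodromy lies in $\exp W_{-k}$. The next component of the map takes values in $\operatorname{gr}_{-k}/F^0$, with differential in $F^{-1}/F^0$. Its periods come from real vectors of weight $-k$ in $F^{-1}$, and these vanish because $k\ge3$. So this component is single-valued, hence constant. Continue by induction. ∎

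**Proposition 6.2.** *Let $V$ be a smooth connected projective variety and $\nu:V\to\bar S$ a morphism with image in a fibre over $B$. If $V$ is a curve, then $\deg\nu^*(-Z_\psi)\ge0$. If $f\nu$ is generically finite onto its image, then $\nu^*(-Z_\psi)$ is big.*

*Proof.* **Step 1: the limit variation.** Let $I$ index the $Z_i$ that contain $\nu(V)$. Let $V^\circ$ be the open set that meets no other $Z_i$. Let $\rho$ be the cone of $\Sigma$ at points of $V^\circ$, let $\tau$ be the cell with $\rho^\circ\subset\tau^\circ$, and put $W=W(\tau)$.

The limit mixed Hodge structures form a variation on the torus bundle over $V^\circ$ defined by the normal bundles of the $Z_i$, $i\in I$. Its monodromy centralizes the cone of the underlying stratum of $\hat S$, and hence $\tau$.

The class $\nu^*c_1(\Lambda)=0$ is represented by the Chern form of the graded variation. This form is semipositive and vanishes only in directions in which the graded period map is stationary [GGLR]. So the graded Hodge structure is locally constant. Its monodromy is finite, hence trivial by neatness.

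Applying this to a small loop near any $p\in V$ and using (H2), we see that $W(\rho_{\nu(p)})=W$. If $\rho=0$, then $f\nu$ is constant and $\nu(V)$ misses $Z_\psi$. So assume $\rho\ne0$.

Let $\mathfrak u$ be the centralizer of $\tau$ in $W_{-1}\mathfrak g_{\mathbb R}$. Comparing Deligne splittings shows that all our limit filtrations lie in one orbit of $\exp\mathfrak u_{\mathbb C}$. Choose an $\mathbb R$-split point $F_0$ in it, and use it to identify $\mathfrak u$ with $\mathfrak z_{<0}$. Write
$$F=\exp(\xi)F_0,\qquad \xi=\xi_1+\xi_2+\cdots,\qquad\xi_k\in\bigoplus_{p<0}\mathfrak z^{p,-k-p}.$$
The $\xi_k$ are multivalued holomorphic functions. Transversality says that $e^{-\xi}de^{\xi}$ takes values in $\bigoplus_q\mathfrak z^{-1,q}$.

Let $t_i$ be local equations of the $Z_i$, read as fibre coordinates when $i\in I$. All the $N_i$ that occur lie in $W_{-2}\mathfrak u$. By the nilpotent orbit theorem,
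$$\xi_1\quad\text{and}\quad\xi_2-\sum_i\frac{\log t_i}{2\pi i}N_i \tag{3}$$
extend holomorphically near every point of $V$.

Thus $d\xi_1$ is a holomorphic one-form on $V$ with values in $\mathfrak z^{-1,0}$. Its periods lie in the image of a lattice of $\mathfrak z_{-1}$. So $\xi_1$ defines a morphism $\alpha:V\to J$, where $J$ is a quotient of $\operatorname{Alb}V$ whose tangent space lies in $\mathfrak z^{-1,0}$.

**Step 2: a metric.** Take $\ell$ as in (P), and put
$$w=\operatorname{Im}\ell(\xi_2)-\tfrac12\,\ell\big(i[\xi_1,\bar\xi_1]\big).$$
This is a component of the invariant $\delta$ of [KNU4, §1.2].

It is invariant under the real group $\exp\mathfrak u$. Indeed, let $a\in\bigoplus_{p<0}\mathfrak z^{p,-1-p}$. Then $\exp(a+\bar a)$ adds $a$ to $\xi_1$ and adds $\ell([\bar a,\xi_1])-\frac12\ell([a,\bar a])$ to $\ell(\xi_2)$. These changes cancel in $w$. Elements of $\exp W_{-2}\mathfrak u$ change $\ell(\xi_2)$ only by a real number.

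So $w$ is single-valued. By (3), the rule $\log\|1\|=2\pi w$ defines a smooth metric on the $\mathbb R$-line bundle
$$L=\nu^*\mathcal O\Big(-\sum\ell(N_i)Z_i\Big),$$
where the sum is over the $Z_i$ that meet $\nu(V)$. Its curvature is a positive multiple of $i\partial\bar\partial\,\ell(i[\xi_1,\bar\xi_1])$. Since $\ell$ is positive, $\ell(i[a,\bar a])>0$ for $0\ne a\in\mathfrak z^{-1,0}$. So the curvature is the pullback by $\alpha$ of a Kähler form on $J$. (Compare the theta bundle formula of [GGR].)

Since $\ell=\psi$ on $\rho$, we obtain
$$\nu^*(-Z_\psi)=L+\Delta,\qquad\Delta=\sum_{i\notin I}(\ell-\psi)(N_i)\,\nu^*Z_i. \tag{4}$$
By (P), $\Delta$ is effective, and its support is exactly the set of $p$ with $\rho_{\nu(p)}\ne\rho$. This proves the first assertion.

**Step 3: bigness.** Assume $f\nu$ is generically finite. By (4), it suffices to show that $\Delta$ is big on each component $V'$ of a general fibre of $\alpha$.

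On $V'$ the function $\xi_1$ is constant. So the monodromy lies in $\exp W_{-2}\mathfrak u$ and translates $\xi_2$ by rational vectors modulo $F^0$. Transversality gives $d\xi_2\in\mathfrak z^{-1,-1}$, so these vectors are Hodge classes.

The Hodge structure $\mathfrak z_{-2}$ is polarizable. We can therefore choose rational Hodge linear forms $\lambda_1,\dots,\lambda_r$ on it whose common kernel in the span of the rational Hodge classes is $\langle\rho\rangle$. After scaling the $\lambda_j$, the functions
$$\chi_j=\exp(2\pi i\,\lambda_j(\xi_2))$$
are single-valued. By (3), they are rational functions on $V'$ with zeros and poles in $\operatorname{supp}\Delta$. If they define a generically finite map, then $\Delta|_{V'}$ is big.

Otherwise, through a general point of $V'$ there is a complete curve $C$ on which all $\chi_j$ are constant. The monodromy along $C$ then lies in $\exp(\langle\rho\rangle+W_{-3}\mathfrak u)$.

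At a point $p$ of the normalization of $C$, the local monodromy logarithm is, modulo $\langle\rho\rangle$, a strictly positive combination of the $N_i$ at $p$ with $i\notin I$. By (H1), this combination lies in $\langle\rho\rangle\cap\rho_{\nu(p)}=\rho$. Since $\rho$ is a face, $\rho_{\nu(p)}=\rho$.

Thus, modulo $\langle\rho\rangle_{\mathbb C}$, the function $\xi_2$ is holomorphic and single-valued on $C$, hence constant. Lemma 6.1, applied to $(\langle\rho\rangle+W_{-3}\mathfrak u)/\langle\rho\rangle$, shows that $\Phi_\Sigma$ is constant on $C$. This contradicts generic finiteness. ∎

Let $Y'$ be an irreducible subspace of positive dimension in a fibre of $\pi$. Choose a smooth projective $V\to\bar S$ that maps generically finitely onto $Y'$. By Proposition 6.2, $-Z_\psi$ is nef and big on $V$. Hence $(-Z_\psi)^{\dim Y'}\cdot Y'>0$.

The Nakai–Moishezon criterion holds for proper algebraic spaces [K, Thm. 3.11]. So $-Z_\psi$ is ample on the fibres of $\pi$, and therefore $\pi$-ample. Hence $m\Lambda-Z_\psi$ is ample on $Y$ for large $m$. This proves Theorem A. ∎

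By Step 1, a fibre of $\pi$ that meets the complement of $Z_\psi$ is a point. So $\pi$ is birational, and it is the blow-up of $\pi_*\mathcal O_Y(-kZ_\psi)$ for large divisible $k$.

## 7. Proof of Theorem B

We need a local form of Theorem A. Let $M$ be a disc bundle over $\hat S$, with boundary divisor the zero section together with the preimage of $\hat S\setminus S$. Suppose the complement carries a pure variation with neat monodromy, and that $\Lambda$ is semiample on the zero section. Then there are a monodromy complex for $M$ and a compatible toroidal modification of $M$ such that the conclusion of Theorem A holds on the strict transform $\bar S$ of the zero section.

The proof is the same. Lemma 2.2 and §§3–5 use only finitely many Hodge cones and their inclusions. Lemma 2.3 and §6 use only the projective variety $\bar S$, the semiampleness of $\Lambda$ on it, and the local period maps along it.

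We now construct such an $M$ from the mixed variation. The idea of placing mixed objects inside degenerating pure ones comes from [P] and [KNU]. Here we need a global version, which retains extension data of levels one and two.

**Step 1: linear algebra.** Let $W$ now denote the weight filtration of the mixed variation. Let $G$ be the group of automorphisms of $(H,W)$ that preserve the graded polarizations. A rational splitting of $W$ gives $\mathfrak g=\bigoplus_{k\le0}\mathfrak g_k$ and a subgroup $G_0$ with Lie algebra $\mathfrak g_0$. For $k<0$, the space $\mathfrak g_k$ has weight $k$ and a $G_0$-invariant polarization $Q_k$.

Put $E_0=\mathbb Q\oplus\mathfrak g_{-2}(-1)$, with its polarization $(\,,)$. Embed $\mathfrak g_{-2}$ in the symmetric forms on $E_0$ by
$$j(k)\big((t,x),(t',x')\big)=t\,Q_{-2}(k,x')+t'\,Q_{-2}(k,x).$$
On $E_0\otimes\mathfrak g_{-1}$ define
$$Q(x\otimes a,x'\otimes a')=K\,(x,x')\,Q_{-1}(a,a')-\tfrac12\,j([a,a'])(x,x').$$
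For a large integer $K$ this is a polarization at one point of the graded period domain. By homogeneity it is one at every point.

Let $E_{-1}$ be the direct sum of this space and the $\operatorname{gr}^W_wH$, each tensored with a fixed polarized Hodge structure so as to have weight $-1$. Put
$$\tilde H=E_0\oplus E_{-1}\oplus E_0^\vee(1),$$
and extend $Q$ to a symplectic form by $Q(x,\lambda)=\lambda(x)$ for $x\in E_0$ and $\lambda\in E_0^\vee(1)$.

Symmetric forms on $E_0$ act as skew maps $E_0\to E_0^\vee(1)$. Let $N_0$ be the map given by $(\,,)$. It polarizes $\tilde H$. For $a\in\mathfrak g_{-1}$, let $\tilde a$ be the skew operator of degree $-1$ with $\tilde ax=x\otimes a$ on $E_0$. Then
$$[\tilde a,\tilde a']=j([a,a'])-2K\,Q_{-1}(a,a')\,N_0 .$$
So $G_0$ and these operators generate a subgroup $\tilde G\subset\operatorname{Sp}(\tilde H)$. It is a central extension of $G/\exp W_{-3}\mathfrak g$ by the one-parameter group of $N_0$, compatibly with Hodge types. The $\tilde G_{\mathbb C}$-orbit of a split Hodge filtration on $\tilde H$ is a principal $\exp(\mathbb CN_0)$-bundle over $\exp(W_{-3}\mathfrak g_{\mathbb C})\backslash\check D$.

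Rescaling the lattices in the three summands of $\tilde H$ ensures that every element of $\Gamma$ has a lift preserving the lattice. Let $\tilde\Gamma$ be the group of these lifts. It is neat. Rescale $N_0$ so that $\exp N_0$ generates $\tilde\Gamma\cap\exp(\mathbb RN_0)$.

Pull back the principal bundle by the lifted period map and pass to the quotient by monodromy. This gives a $\mathbb C^*$-bundle over $S$, carrying a local system with fibre $\tilde H$ and a Hodge filtration. The filtration is horizontal because $N_0$ has type $(-1,-1)$.

**Step 2: extension over $\hat S$.** At a boundary point, choose lifts $\tilde N_i\in\log\tilde\Gamma$ of the $N_i$. The Deligne grading of the limit mixed Hodge structure differs from our grading of $W$ by an element of $\mathfrak g_{\mathbb C}$. It therefore has a semisimple lift $\tilde\eta$ acting on $\tilde H$.

The operator $\operatorname{ad}\tilde\eta$ equals $-2$ on $N_0$, and on the $\tilde N_i$ modulo $N_0$. By semisimplicity it equals $-2$ on their span. The commutators $[\tilde N_i,\tilde N_k]\in\mathbb QN_0$ have weight $-4$, so they vanish. Also, $\tilde\eta$ defines the relative monodromy filtration. So the $\tilde N_i$ generate a mixed nilpotent orbit [KNU3, 1.3.4].

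By [KNU, Prop. 3.5], a mixed nilpotent orbit polarized by $N_0$ has the following property: for $a\gg0$, the operators $N_0$ and $\tilde N_i+aN_0$ generate a pure nilpotent orbit.

The lifts can be chosen consistently along each boundary component. Indeed, transport around a loop is induced by an element of $\tilde\Gamma$ and sends $\tilde N_i$ to $\tilde N_i+cN_0$. If $c\ne0$, its powers give infinitely many embeddings of the Hodge cone spanned by $N_0$ and $\tilde N_i+aN_0$ into itself. This contradicts Lemma 2.1.

Locally the mixed period map is $\exp(\sum z_iN_i)F(t)$, with $t_i=e^{2\pi iz_i}$ and $F$ holomorphic. Lift $F$ to a holomorphic $\tilde F$. The expression
$$\exp\Big(z_0N_0+\sum z_i\tilde N_i\Big)\tilde F(t)$$
gives a fibre coordinate $e^{2\pi iz_0}$ on the $\mathbb C^*$-bundle. These coordinates extend it to a line bundle on $\hat S$.

Being a polarized log Hodge structure is an open condition for horizontal filtrations [KNU, Prop. 2.1]. By compactness, we may replace every $\tilde N_i$ by $\tilde N_i+aN_0$, for a single large $a$, so that the condition holds along the zero section. It then holds on a disc bundle $M$.

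On the zero section, $\Lambda$ is the Griffiths bundle of the three graded pieces of $\tilde H$. It is semiample by (R2). The local form of Theorem A now gives a complex $\tilde\Sigma$ and a morphism $f:\bar S\to Y$ with $Y$ projective.

**Step 3: comparison.** Let $\sigma$ be a cone of a mixed nilpotent orbit, $W'$ its relative monodromy filtration, and $\mathfrak c$ its centralizer in $\mathfrak g$. By [KNU3, 1.2.1.3],
$$\mathfrak c\cap W_{-3}\mathfrak g\subset W'_{-3}\mathfrak g. \tag{5}$$
Nonzero morphisms of type $(-1,-1)$ do not lie in $W'_{-3}$. So $\langle\sigma\rangle$ injects into $\mathfrak g/W_{-3}$.

It follows that the cones of $\tilde\Sigma$ containing $N_0$ project to a monodromy complex $\Sigma$ for the mixed variation, and that $\bar S$ is a model for it. On $\bar S$, the map $\Phi_{\tilde\Sigma}$ records the mixed nilpotent orbit modulo $\exp W_{-3}\mathfrak g_{\mathbb C}$. Therefore $f$ contracts every curve on which $\Phi_\Sigma$ is constant.

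Conversely, let $f$ contract a curve $C$. The cone $\rho$ is then constant along $C$. Take $\sigma=\rho$ above, and put
$$\mathfrak m=\langle\rho\rangle+(\mathfrak c\cap W_{-3}\mathfrak g).$$

Modulo $F^0$, the derivative of the limit filtration along $C$ lies in $\langle\rho\rangle+W_{-3}\mathfrak g$. It also lies in $\mathfrak c$, by strictness, since the filtration remains transversal for $\rho$. The functor $U\mapsto U_{\mathbb C}/F^0$ is exact on mixed Hodge structures, so the derivative lies in $\mathfrak m_{\mathbb C}/F^0$. Thus the limit filtrations stay in one orbit of $\exp\mathfrak m_{\mathbb C}$.

The monodromy along $C$ centralizes $\rho$, and its lift stabilizes the pure nilpotent orbit. By [KU, Prop. 7.4.3] it lies in $\exp\mathfrak m$. By (5), Lemma 6.1 applies to $\mathfrak m/\langle\rho\rangle$. So $\Phi_\Sigma$ is constant on $C$. ∎
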